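\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cB}{\mathcal B}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\fh}{\mathfrak h}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\ev}{ev}

\begin{document}
\title{Spin correlations of the Ising model in a magnetic field:\\ The particle spectrum and its scaling limit}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider the $2D$ Ising model in a magnetic field, a non-integrable deformation of Onsager's model. We prove that, at every temperature and every non-zero field, the spectrum of the transfer matrix at fixed momentum is discrete below twice the mass gap $M$. At and above the critical temperature, the number of levels below $(2-\varepsilon)M$ stays bounded as the critical point is approached. It follows that the magnetic scaling limit on the critical isotherm contains a particle: the lowest mass $m_1$ is an isolated atom of the spectral measure of the magnetization, this measure is discrete on $[m_1,2m_1)$, and $M/h^{8/15}\to m_1$. Below the critical temperature we show that a weak field breaks the two-kink continuum into an unbounded number of isolated levels, as predicted by McCoy and Wu.

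The proof uses no small parameter. It rests on a strong mixing estimate which is uniform in the lattice spacing, and on a decomposition of the transfer matrix into a part of finite rank and a part which decays at almost twice the rate $M$.
\end{abstract}

\tableofcontents

\section{Introduction}

The planar Ising model in zero field is a theory of free fermions \cite{Ons44,SML64}, and most of what is known about its critical point comes from this fact. A long-standing goal is to understand what happens when the free fermion structure is destroyed. For weak interactions which are even under spin flip, there is by now a good answer at the critical point. Constructive Renormalization Group methods gave the scaling limit of the energy correlations in the plane \cite{GGM12} and in the cylinder \cite{AGG23}, and of the boundary spin correlations \cite{CGG24}. The recent preprints \cite{OAI26a,OAI26b} treat bulk spin correlations and interfaces in general domains. In all these cases the perturbation is irrelevant, and the limit is the free one.

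A magnetic field is different, because it is relevant and leads to an interacting massive field theory. Antinucci, Giuliani and Greenblatt \cite[Section~1]{AGG23} single out this direction as one to which their methods do not apply. We study it for the measure $\mu=\mu_{\beta,h}$ on $\{\pm1\}^{\Z^2}$ with formal weight
\begin{equation}\label{model}
\exp\Big(\beta\sum_{\{z,z'\}:\,|z-z'|=1}\sigma_z\sigma_{z'}+h\sum_z\sigma_z\Big),\qquad \beta>0,\quad h\ge0,
\end{equation}
obtained as a limit with plus boundary conditions.

The predictions for this model concern particles. At $\beta=\beta_c$, Zamolodchikov \cite{Zam89} predicted that the scaling limit contains eight of them, three of which are lighter than twice the lowest mass. For $\beta>\beta_c$, McCoy and Wu \cite{MW78} predicted that a weak field confines the kinks, so that the two-kink continuum breaks into a large number of bound states; see \cite{FZ03} for the full picture. On the rigorous side, the scaling limit at $\beta_c$ was constructed by Camia, Garban and Newman \cite{CGN16}, and Camia, Jiang and Newman \cite{CJN20a} proved that it has a mass gap (see also \cite{KR22}). A gap does not imply a particle, since the spectrum could begin with a continuum, as it does at $h=0$, $\beta>\beta_c$. Whether the lowest mass is an isolated point of the spectrum is a question raised in \cite{CJN20b}, and to our knowledge it has remained open.

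\paragraph{Main results.}
We write $z=(z_0,z_1)$, think of $z_0$ as time, and denote by $\tau_z$ the translation by $z$. A function is \emph{local} if it depends on finitely many spins. The mass gap is
\[
M=M(\beta,h):=-\lim_{n\to\infty}\tfrac1n\log\Cov(\sigma_0,\sigma_{(n,0)}).
\]
It is finite, and it is positive if $h>0$ \cite{LP68} or $\beta\neq\beta_c$. For $p\in(-\pi,\pi]$, let $H_p\ge M$ be minus the logarithm of the transfer matrix at momentum $p$, acting on the orthogonal complement of the vacuum. Its definition is recalled in Section~\ref{sec:transfer}.

\begin{theorem}\label{thm:lattice}
Assume that $h>0$, or that $h=0$ and $\beta<\beta_c$. For every $\varepsilon\in(0,1)$ there is $N<\infty$ such that, for all $p$, the spectral subspace of $H_p$ for the interval $[0,(2-\varepsilon)M]$ has dimension at most $N$. In particular, if $E_k(p)$ are the eigenvalues in this interval, then for all local $F,G$
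\begin{equation}\label{expansion}
\sum_{x\in\Z}e^{-ipx}\Cov(F,\tau_{(n,x)}G)=\sum_kA_k(F,G,p)\,e^{-E_k(p)n}+O\big(e^{-(2-\varepsilon)Mn}\big)\qquad(n\to\infty).
\end{equation}
The gap $M$ is an eigenvalue of $H_0$. Moreover, if $\beta\le\beta_c$ and $M\le1$, then $N=N(\varepsilon)$ can be chosen independently of $\beta$ and $h$.
\end{theorem}

The threshold $2M$ cannot be improved: for $h=0$ and $\beta<\beta_c$ the two-fermion continuum of $H_0$ starts there.

The uniformity of $N(\varepsilon)$ allows us to pass to the scaling limit. Under $\mu_{\beta_c,a^{15/8}}$, the field $\Phi_a=a^{15/8}\sum_z\sigma_z\delta_{az}$ converges in law, as $a\to0$, to a Euclidean invariant random distribution $\Phi$ \cite{CGN16}. By \cite{CJN20a,CJN20b}, the covariance kernel of $\Phi$ has the representation
\begin{equation}\label{KL}
\mathcal G(x)=\frac1\pi\int m\,K_0(m|x|)\,d\rho(m),\qquad x\in\mathbb R^2\setminus\{0\},
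\end{equation}
where $K_0$ is the modified Bessel function, $\rho$ is a finite non-zero measure, and $m_1:=\min\operatorname{supp}\rho>0$.

\begin{theorem}\label{thm:limit}
For every $\varepsilon\in(0,1)$, the restriction of $\rho$ to $[m_1,(2-\varepsilon)m_1)$ consists of at most $N(\varepsilon)$ atoms $m_1<m_2<\dots$. In particular $m_1$ is an isolated atom, and there are $Z_k>0$ such that
\[
\mathcal G(x)=\sum_kZ_k\,K_0(m_k|x|)+O\big(e^{-(2-\varepsilon)m_1|x|}\big)\qquad(|x|\to\infty).
\]
Moreover, $\lim_{h\downarrow0}M(\beta_c,h)/h^{8/15}=m_1$.
\end{theorem}

Below the critical temperature, let $\gamma(k)>0$ be Onsager's kink energy, defined by $\cosh\gamma(k)=\cosh2\beta\coth2\beta-\cos k$. At $h=0$ the spectrum of $H_0$ starts with the two-kink continuum $[2\gamma(0),2\gamma(\pi)]$.

\begin{corollary}\label{cor:conf}
Let $\beta>\beta_c$. For every $h>0$, the spectrum of $H_0$ below $4\gamma(0)$ consists of isolated eigenvalues of finite multiplicity. Every non-empty open subinterval of $\big(2\gamma(0),\min\{2\gamma(\pi),4\gamma(0)\}\big)$ contains one of them, for all sufficiently small $h>0$. In particular, their number tends to infinity as $h\downarrow0$.
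\end{corollary}

\paragraph{Method of proof, motivations and comparison with previous works.}
Theorem~\ref{thm:lattice} is an analogue, for an infinite system, of the Hunziker--van Winter--Zhislin theorem on the essential spectrum of $N$-body Hamiltonians. Results of this kind have been obtained by convergent expansions: for the Ising model at high temperature \cite{MS70}, for various lattice models at extreme parameters \cite{BF85}, and for weakly coupled $P(\phi)_2$ theories \cite{GJS74,SZ76}. Without a small parameter, Ornstein--Zernike theory gives the leading term of \eqref{expansion} for the spin correlation, when $\beta<\beta_c$, $h=0$ \cite{CIV03} and when $h\ne0$ \cite{Ott20}. Those results do not describe the spectrum up to $2M$, and they are not uniform near the critical point. A uniform Ornstein--Zernike theory was developed in \cite{DM25} for the random-cluster model in zero field.

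Our argument is as follows. Take a function of the spins on one row, and its conditional expectation given a distant row. Decompose the result into components indexed by intervals of that row. The component of an interval is a mixed second difference with respect to its two ends. If the ends are far apart, each of them must separately influence the original function. Each influence decays at rate $M$, so the component decays at rate $2M$. Short intervals, taken modulo translations, contribute an operator of finite rank. This is a quasi-compactness argument in the tradition of Doeblin--Fortet and Ionescu Tulcea--Marinescu \cite{ITM50}. Weighted spaces of local components have been used in a similar way for coupled map lattices \cite{BK96,KL06}.

Two further steps are needed. First, the influences must decay at the sharp rate $M$ under arbitrary conditioning, and uniformly in the lattice spacing. We obtain this from the spectral gap itself, using the inequality of Ding, Song and Sun \cite{DSS23} and the crossing estimates of \cite{DHN11} to control what happens next to the conditioned spins. The passage to strong mixing uses Dobrushin's contraction argument \cite{Dob68}, and is modelled on \cite{MOS94}. Second, we must show that the lowest level does not decouple from the magnetization in the scaling limit. This follows from the FKG inequality, once one knows that a strong macroscopic field has the same effect as fixing the spins.

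\paragraph{Generalizations and perspectives.}
We do not determine the number of particles at $\beta_c$, or the mass ratios of \cite{Zam89}: Theorem~\ref{thm:limit} guarantees only one particle. We do not prove the Airy law for the positions of the levels in Corollary~\ref{cor:conf}. For $\beta>\beta_c$ our constants depend on $(\beta,h)$, so that corollary concerns the lattice model only. A weak mixing estimate which is uniform in the near-critical window would be the main ingredient for extending it to the scaling limit. It also remains to show that the magnetic scaling limit is unchanged by the multi-spin interactions of \cite{AGG23}.

\paragraph{Summary and roadmap.}
\begin{itemize}
\item Section~\ref{sec:rep} recalls the transfer matrix and collects a priori bounds on the dependence between sets of spins.
\item Section~\ref{sec:mix} proves strong mixing on a grid of rows, and the sharp decay rate $M$. The input for $\beta>\beta_c$ is verified in Appendix~\ref{app}.
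\item Section~\ref{sec:spec} constructs the decomposition of the transfer matrix, and proves Theorem~\ref{thm:lattice} and Corollary~\ref{cor:conf}.
\item Section~\ref{sec:limit} proves Theorem~\ref{thm:limit}.
\end{itemize}
The positive constants $C,c$ may change from line to line.

\section{Transfer matrix representation of the correlations}\label{sec:rep}

\subsection{The spectrum at fixed momentum}\label{sec:transfer}

Let $R_n=\{n\}\times\Z$. Given the spins on a row, the two half-planes which it bounds are independent under $\mu$ \cite{Fol80,Gol80}. The rows therefore form a stationary Markov chain. By reflection positivity through rows and between rows \cite{FILS78}, its transition operator is self-adjoint and non-negative.

By the FKG inequality, the covariance of two local functions is bounded by a constant times the sum of the spin covariances between their supports. By Cauchy--Schwarz, $\Cov(\sigma_0,\sigma_{(n,x)})\le\Cov(\sigma_0,\sigma_{(n,0)})$. Hence the transition operator has norm $e^{-M}$ on the complement of the constants, an observation which goes back to \cite{Sim73}. Thus
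\begin{equation}\label{gap}
|\Cov(F,G)|\le e^{-Mn}\|F\|_2\|G\|_2
\end{equation}
whenever $F$ and $G$ depend on two horizontal, or two vertical, half-planes at distance $n$.

Let $\theta$ be the reflection through $R_0$. For local $F,G$ supported in $\{z_0\ge0\}$, set
\[
\langle F,G\rangle_p:=\sum_{x\in\Z}e^{-ipx}\Cov(\theta\bar F,\tau_{(0,x)}G).
\]
The sum converges by \eqref{gap}. We have $\langle F,F\rangle_p=\lim_{L}(2L)^{-1}\Cov(\theta\bar F_L,F_L)\ge0$, where $F_L=\sum_{|x|\le L}e^{-ipx}\tau_{(0,x)}F$. Let $\cH_p$ be the associated Hilbert space. The same formula shows that $\tau_{(1,0)}$ induces a self-adjoint operator $T$ on $\cH_p$ with $0\le T\le e^{-M}$. We set $H_p=-\log T$.

\subsection{A measure of dependence}

For disjoint finite sets $A,B,S$ of sites, define
\[
I(A,B\,|\,S):=\max_{\xi,\eta,\zeta}\Big|\log\frac{\mu(\xi,\eta\,|\,\zeta)}{\mu(\xi\,|\,\zeta)\,\mu(\eta\,|\,\zeta)}\Big|,
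\]
where $\xi,\eta,\zeta$ are configurations on $A,B,S$. We call the spins of $S$ \emph{pinned}, and omit $S$ if it is empty. For infinite $B$ we take the supremum over its finite subsets. The quantity $I$ is symmetric and increasing in $A$ and $B$. Factorizing the conditional probabilities gives
\begin{equation}\label{chain}
I(A,B\cup B'|S)\le I(A,B|S)+I(A,B'|S\cup B),\qquad I(A,B|S\cup S')\le2I(A\cup S',B|S).
\end{equation}

\begin{lemma}\label{lem:extreme}
For any ferromagnetic Ising measure with arbitrary external fields,
\[
I(A,B|S)\le\Delta:=\max_\zeta\,\log\frac{\mu(+,+|\zeta)\,\mu(-,-|\zeta)}{\mu(+,-|\zeta)\,\mu(-,+|\zeta)},
\]
where $\pm$ denote the constant configurations on $A$ and on $B$.
\end{lemma}

\begin{proof}
Fix $\zeta$ and let $L(\xi,\eta)=\log\mu(\xi,\eta|\zeta)$. Marginals inherit the FKG lattice condition, so $L(\xi,\eta)-L(\xi,\eta')$ increases in $\xi$ when $\eta\ge\eta'$. Let $D=L(+,\cdot)-L(-,\cdot)$ and $g=L(\xi,\cdot)-L(\xi',\cdot)$. Then $|g(\eta)-g(\eta')|\le D(\eta)-D(\eta')$ for $\eta\ge\eta'$. For general $\eta,\eta'$, apply this through $\eta\wedge\eta'$ and through $\eta\vee\eta'$, and average the two bounds. We get $|g(\eta)-g(\eta')|\le D(\eta\vee\eta')-D(\eta\wedge\eta')\le\Delta$. Hence $\mu(\xi|\eta,\zeta)\le e^\Delta\mu(\xi|\eta',\zeta)$ for all $\xi,\eta,\eta'$, and the claim follows.
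\end{proof}

The next lemma turns the gap into a bound on $I$.

\begin{lemma}\label{lem:gap}
Let $A\subset\{z_0\le0\}$, $B\subset\{z_0\ge n\}$ and $1\le s\le n/2$. Suppose that $I(A,R_s)\le D$ and $I(B,R_{n-s})\le D$. If $\vartheta:=e^{2D-M(n-2s)}\le\frac12$, then $I(A,B)\le2\vartheta$.
\end{lemma}

\begin{proof}
The functions $u=\mu(\xi|\sigma_{R_s})/\mu(\xi)$ and $v=\mu(\eta|\sigma_{R_{n-s}})/\mu(\eta)$ have mean $1$ and are bounded by $e^D$. By the Markov property, $\mu(\xi,\eta)/(\mu(\xi)\mu(\eta))=1+\Cov(u,v)$. Now apply \eqref{gap}.
\end{proof}

\subsection{Comparison with the critical model in zero field}

We use two published results.
\begin{itemize}
\item \cite{DSS23} Consider a ferromagnetic Ising model on a finite graph, with arbitrary external fields, and two vertices $o,b$. Then $\E[\sigma_o|\sigma_b=+]-\E[\sigma_o|\sigma_b=-]$ is at most its value $2\langle\sigma_o\sigma_b\rangle_0$ in zero field. In particular $\Cov(\sigma_o,\sigma_b)\le\langle\sigma_o\sigma_b\rangle_0$.
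\item \cite{DHN11} For the critical FK-Ising model in a rectangle of bounded aspect ratio, the crossing probabilities are bounded away from $0$ and $1$, uniformly in the size and in the boundary conditions.
\end{itemize}

\begin{lemma}\label{lem:compare}
Consider the Ising model on a subgraph of $\Z^2$, with $\beta\le\beta_c$ and arbitrary external fields. The following bounds hold with absolute constants, for all $s\ge2$.
\begin{itemize}
\item[(i)] If $A$ lies in a rectangle of perimeter $w$, and $B$ is at distance at least $s$ from this rectangle, then $I(A,B|S)\le C(1+w/s)$.
\item[(ii)] Suppose that the sites which can be reached from $A$ without visiting $B\cup S$ lie in a horizontal strip of height $3s$. If $B$ is at distance at least $ds$ from a vertical strip containing $A$, with $d\ge1$, then $I(A,B|S)\le Ce^{-cd}$.
\end{itemize}
\end{lemma}

\begin{proof}
It is enough to consider finite graphs. Absorb the pinned spins into the external fields, and contract $A$ and $B$ to two vertices $o$ and $b$. The joint law of $\sigma_o,\sigma_b$ is proportional to $\exp(K\sigma_o\sigma_b+g_1\sigma_o+g_2\sigma_b)$, where $4K$ is the logarithm appearing in Lemma~\ref{lem:extreme}. Changing the field at $o$ does not affect $K$, so we may assume $g_1=0$. Then \cite{DSS23} gives $\tanh K\le\langle\sigma_o\sigma_b\rangle_0$. The right side is the probability that $A$ is connected to $B$ in the zero-field FK model, with $S$ deleted and each of $A$, $B$ wired. Away from $A$ and $B$, this model is dominated by the critical one with wired boundary conditions.

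In case (i), a dual circuit separating $A$ from $B$ can be built from $O(1+w/s)$ rectangle crossings. By \cite{DHN11} and FKG, $1-\tanh K\ge e^{-C(1+w/s)}$. In case (ii), a connection must cross $\lfloor d\rfloor$ consecutive rectangles of width $s$ and height $3s$, either on the left or on the right of $A$. Hence $\tanh K\le\min\{1-c,2(1-c)^{\lfloor d\rfloor}\}$. Conclude by Lemma~\ref{lem:extreme}.
\end{proof}

\begin{lemma}\label{lem:rect}
Let $\beta\le\beta_c$ and $s\ge6$. Let $Q$ be a rectangle of width $w$ and height at most $3s$, with top side $Q^{\rm top}$ and vertical sides $Q^{\rm vert}$. Let $A,S\subset Q$ be disjoint and at distance at least $s$ from $Q^{\rm top}$. Assume that $\vartheta:=e^{C(1+w/s)-Ms/3}\le\frac12$, for a suitable absolute $C$. Then $I(A\cup S,Q^{\rm top})\le2\vartheta$.

Suppose in addition that $S$ contains the bottom side, and that $A$ is at distance at least $ds$ from $Q^{\rm vert}$, with $d\ge1$. (The corners of $Q$ are ignored, and $S\cap Q^{\rm vert}=\emptyset$.) Then
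\[
I(A,Q^{\rm top}\cup Q^{\rm vert}\,|\,S)\le4\vartheta+Ce^{-cd}.
\]
\end{lemma}

\begin{proof}
The first bound is Lemma~\ref{lem:gap}, with buffer $\lfloor s/3\rfloor$ and with $D$ given by Lemma~\ref{lem:compare}(i). By \eqref{chain}, the second quantity is at most $2I(A\cup S,Q^{\rm top})+I(A,Q^{\rm vert}|S\cup Q^{\rm top})$. Lemma~\ref{lem:compare}(ii) bounds the last term.
\end{proof}

\section{Mixing estimates}\label{sec:mix}

Fix an integer $t$. The \emph{grid} is the union of the rows $R_{kt}$, $k\in\Z$. We divide it into \emph{blocks} $\{kt\}\times[jt,(j+1)t)$, labelled by $(k,j)\in\Z^2$. We write $|x-y|$ for the $\ell^1$ distance between the labels of two blocks.

\subsection{A finite-size condition}

The strip between $R_{-t}$ and $R_t$ is a one-dimensional system. It has a unique Gibbs measure for each choice of the spins on these two rows and on a set of pinned blocks of $R_0$. Consider the following three conditions, with constants $\ell\ge1$, $\delta_0$ and $C_0$. They are required to hold for all such choices.
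\begin{itemize}
\item[(S1)] Changing the spins of one block $z$, which lies in $R_{\pm t}$ or is a pinned block of $R_0$, changes the law of the spins of the strip at horizontal distance at least $dt$ from $z$ by at most $3e^{-d/\ell}$ in total variation.
\item[(S2)] Changing the spins of one block of $R_{\pm t}$ changes the law of $\sigma_{R_0}$ by at most $\delta_0$ in total variation.
\item[(S3)] If $y$ is a block and $B$ is at distance at least $t/2$ from $y$, then $I(y,B|S)\le C_0$ for every finite $S$.
\end{itemize}
Let $c_*$ be a small absolute constant, fixed in the proof of Proposition~\ref{prop:strong}.

\begin{proposition}\label{prop:S}
Under the assumptions of Theorem~\ref{thm:lattice}, there is $t$ such that (S1)--(S3) hold with $\ell^2\delta_0\le c_*$. If $\beta\le\beta_c$ and $M\le1$, one can take $t=\lceil\lambda_0/M\rceil$, where $\lambda_0,\ell,\delta_0,C_0$ are absolute constants.
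\end{proposition}

\begin{proof}
The case $\beta>\beta_c$ is treated in Appendix~\ref{app}. Let $\beta\le\beta_c$. Lemma~\ref{lem:compare} gives (S1) and (S3), with absolute $\ell$ and $C_0$, for all $t\ge6$.

For (S2), we shift the picture so that the block $z$ lies in $R_0$, and we study the law of $\sigma_{R_t}$. Let $z$ change from $\xi$ to $\xi'$. The new law has a density with respect to the old one which is proportional to
\[
r(\eta)=\E\Big[\exp\Big(\beta\sum_{x\in z}(\xi'_x-\xi_x)\sigma_{x+(1,0)}\Big)\Big].
\]
Here the expectation is taken in the strip between $R_0$ and $R_t$, with the old spins on $R_0$ and with $\eta$ on $R_t$.

Let $Q$ be the rectangle with bottom side in $R_{-1}$ and top side in $R_t$, extending $dt$ to the left and to the right of $z$. Let $S$ consist of its bottom side and of the other sites of $R_0$ in its interior. Then $r(\eta)$ is an average, over the spins on $Q^{\rm vert}$, of the corresponding expectation in $Q$. Up to a factor which does not depend on the spins on $Q^{\rm top}\cup Q^{\rm vert}$, the latter equals $\mu(\xi'|\cdot)/\mu(\xi|\cdot)$, where we condition on $Q^{\rm top}\cup Q^{\rm vert}\cup S$. By Lemma~\ref{lem:rect} with $s=t$, the oscillation of $\log r$ is therefore at most
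\[
4I(z,Q^{\rm top}\cup Q^{\rm vert}|S)\le Ce^{Cd-Mt/3}+Ce^{-cd}.
\]
Take $d$ to be a small multiple of $Mt$. This gives $\delta_0\le Ce^{-cMt}$, and it remains to choose $Mt$ large.
\end{proof}

From now on $t$ is fixed as in Proposition~\ref{prop:S}, and $\lambda:=Mt$. In the rest of this section and in Section~\ref{sec:spec}, constants depend only on $\ell$, $C_0$, upper and lower bounds on $\lambda$, and, later, on $\varepsilon$. They are thus independent of $(\beta,h)$ when $\beta\le\beta_c$ and $M\le1$.

\subsection{Strong mixing on the grid}

\begin{proposition}\label{prop:strong}
Let $\kappa=1/(4\ell)$, and let $S$ be a finite union of blocks.
\begin{itemize}
\item[(i)] Let $F$ depend on the spins within distance $nt$ of a block $y$. Changing the spins of one block $x\subset S$ changes $\E[F|\sigma_S]$ by at most $C_n\|F\|_\infty e^{-\kappa|x-y|}$.
\item[(ii)] If $x,y$ are distinct blocks outside $S$, and are not neighbours in the same row, then $I(x,y|S)\le Ce^{-\kappa|x-y|}$.
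\end{itemize}
\end{proposition}

\begin{proof}
(i) Freeze the spins of $S\setminus x$. For a function $G$ of the grid spins, let $\osc_zG$ be its largest change when only the block $z$ is modified. Set
\[
U(G)=\sum_{z\not\subset S}e^{\kappa|z-y|}\osc_zG,\qquad V(G)=e^{\kappa|x-y|}\osc_xG.
\]
Let $G_0$ be the conditional expectation of $F$ given the whole grid. It depends on finitely many rows. By (S1), applied with all the blocks of the middle row pinned, $U(G_0)+V(G_0)\le C_n\|F\|_\infty$.

Let $Q_k$ be the operator which integrates out the unpinned blocks of $R_{kt}$, given the rest of the grid. It does not change conditional expectations given $\sigma_S$. Let $z$ be a block of $R_{(k\pm1)t}$, or let $z=x$ if $x\subset R_{kt}$. We claim that
\begin{equation}\label{dob}
\osc_z(Q_kG)\le\osc_zG+2\sum_wc_{d(z,w)}\osc_wG.
\end{equation}
Here $w$ runs over the unpinned blocks of $R_{kt}$, and $d(z,w)$ is the horizontal distance between the labels. The number $c_d$ bounds the effect of $z$, in total variation, on the joint law of the blocks $w$ with $d(z,w)\ge d$.

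To prove \eqref{dob}, let $G^{[d]}$ be obtained from $G$ by setting to $+$ the blocks $w$ with $d(z,w)<d$, and write $G=G^{[\infty]}+\sum_{d\ge0}(G^{[d]}-G^{[d+1]})$. Among the integrated blocks, the $d$-th term depends only on those with $d(z,w)\ge d$. Its supremum norm is at most $\sum_{w:\,d(z,w)=d}\osc_wG$. This gives the claim.

By (S1) we may take $c_d=3e^{-(d-1)/\ell}$. If $z\not\subset R_{kt}$, then by (S2) we may take the geometric mean of this number and $\delta_0$. Let $U_k$ be the contribution of $R_{kt}$ to $U(G)$. By \eqref{dob}, applying $Q_k$ has three effects:
\begin{itemize}
\item it removes $U_k$ from $U$;
\item it adds at most $C\ell\sqrt{\delta_0}\,U_k$ to the contributions of the two adjacent rows, with $C$ absolute, and we fix $c_*$ so that this is at most $U_k/2$;
\item it increases $V$ by at most $CU_k$.
\end{itemize}
Starting from $G_0$, apply alternately all the $Q_k$ with $k$ odd and all those with $k$ even. Then $U$ tends to zero, the total amount removed is at most $2U(G_0)$, and $V$ stays below $V(G_0)+CU(G_0)$. The functions obtained are continuous, so they converge to $\E[F|\sigma_S]$. This proves (i).

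(ii) Fix $\zeta$ on $S$ and $\xi$ on $y$. Let $F$ be the conditional probability of $\xi$, given $\zeta$ and the spins at distance at least $t/2$ from $y$, divided by $\mu(\xi|\zeta)$. It depends only on spins within distance $t$ of $y$, and $e^{-C_0}\le F\le e^{C_0}$ by (S3). Moreover, $\E[F|\zeta,\sigma_x]=\mu(\xi|\zeta,\sigma_x)/\mu(\xi|\zeta)$. Apply (i) with $S\cup x$ in place of $S$.
\end{proof}

By \eqref{chain}, the bound in (ii) can be summed over the blocks of $A$ and $B$ to estimate $I(A,B|S)$.

\subsection{The sharp decay rate}

The rate $\kappa$ is not optimal. Between distant rows we can now recover the true one.

\begin{proposition}\label{prop:sharp}
For $m$ large, every block $x\subset R_0$, and every finite union $S$ of other blocks of $R_0$,
\[
I(x,R_{mt}\,|\,S)\le\delta_m:=Cm^Ce^{-\lambda m}.
\]
\end{proposition}

\begin{proof}
Let $L=\lceil\lambda m/\kappa\rceil+2$. Let $W_0$ and $W_m$ be the unions of the blocks of $R_0$ and $R_{mt}$ whose labels are within horizontal distance $L$ of that of $x$. By \eqref{chain} and Proposition~\ref{prop:strong}(ii), the blocks of $S\cup R_{mt}$ outside these windows can be discarded:
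\[
I(x,R_{mt}|S)\le4I(W_0,W_m)+Ce^{-\kappa L}.
\]
The same proposition gives $I(W_0,R_{jt})\le CLe^{-\kappa j}$, which is at most $1$ for $j=\lceil\kappa^{-1}\log(CL)\rceil$. The same holds for $I(W_m,R_{(m-j)t})$. Lemma~\ref{lem:gap} then yields $I(W_0,W_m)\le2e^{2-\lambda(m-2j)}\le Cm^Ce^{-\lambda m}$.
\end{proof}

\section{The expansion of the transfer matrix}\label{sec:spec}

Fix $\varepsilon\in(0,\frac13)$ and a momentum $p$. No constant below depends on $p$. We will choose $m$ large, depending on $\varepsilon$, and study the spectrum of $P:=T^{mt}$ above
\[
r:=e^{-(2-3\varepsilon)\lambda m}.
\]
This is the spectrum of $H_p$ in $[0,(2-3\varepsilon)M]$.

Since the blocks are only permuted by translations by multiples of $t$, we enlarge $\cH_p$. Let $\widehat\cH$ be defined in the same way from the inner product
\[
(F,G):=\sum_{j\in\Z}e^{-iptj}\Cov(\theta\bar F,\tau_{(0,jt)}G).
\]
We write $[F]$ for the class of $F$ and $|\cdot|$ for the norm. The map $\iota F=t^{-1/2}\sum_{x=0}^{t-1}e^{-ipx}[\tau_{(0,x)}F]$ is an isometry from $\cH_p$ into $\widehat\cH$ which commutes with $T$. It satisfies
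\begin{equation}\label{iota}
(\iota\psi,[F])=t^{-1/2}\langle\psi,F\rangle_p .
\end{equation}
It is therefore enough to study $P$ on $\widehat\cH$.

Label the blocks of $R_0$ by integers, and let $\cF_n$ be the space of functions of the blocks $0,\dots,n-1$. By \eqref{gap} in the horizontal direction,
\begin{equation}\label{norm}
|[F]|\le C\sqrt n\,\|F\|_\infty\qquad\text{for }F\in\cF_n.
\end{equation}

\subsection{Localization on intervals}

For an interval $J$ of blocks of $R_0$, let $\E_J$ be the conditional expectation given $\sigma_J$, with $\E_\emptyset=\E$. For a local $F$ supported in $\{z_0\ge0\}$ and $j\le k$, define
\[
F_{[j,k]}:=\big(\E_{[j,k]}-\E_{[j+1,k]}-\E_{[j,k-1]}+\E_{[j+1,k-1]}\big)F .
\]
By telescoping, $\sum_{J\subset J'}F_J=\E_{J'}F-\E F$ for every interval $J'$. By Proposition~\ref{prop:strong}(i), $\|F_{[j,k]}\|_\infty\le C_Fe^{-\kappa\max\{|j|,|k|\}}$. Hence
\begin{equation}\label{sumJ}
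\sum_JF_J=\E[F|\sigma_{R_0}]-\E F,
\end{equation}
with exponentially fast convergence. The following lemma contains the main estimate.

\begin{lemma}\label{lem:key}
Let $F\in\cF_n$ and $F^+:=\tau_{(mt,0)}F$. Let $d_j$ be the distance from $j$ to $[0,n-1]$. Then
\begin{align}
\|F^+_{[j,k]}\|_\infty&\le Ce^{-\kappa(d_j+d_k)/2}\min\{\|F\|_\infty,\,e^{Cn}\|F\|_1\},\label{key1}\\
\|F^+_{[j,k]}\|_\infty&\le C\big(\delta_m^2+e^{-\kappa(k-j)}\big)\|F\|_\infty\qquad\text{if }k-j\ge2.\label{key2}
\end{align}
\end{lemma}

\begin{proof}
Let $B\subset R_{mt}$ be the union of the $n$ blocks on which $F^+$ depends, and let $S\subset R_0$ be a finite union of blocks other than $j$. By Proposition~\ref{prop:strong}(ii), $I(j,B|S)\le Ce^{-\kappa d_j}$ and $I(B,S)\le Cn$. Hence adding the block $j$ to the conditioning changes $\E[F^+|\sigma_S]$ by at most $Ce^{-\kappa d_j}\,\E[\,|F^+|\;|\,\sigma_S]$. The last expectation is at most $\min\{\|F\|_\infty,e^{Cn}\|F\|_1\}$. Now $F^+_{[j,k]}$ is a difference of at most two such changes. The same holds with $k$ in place of $j$, and \eqref{key1} follows.

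For \eqref{key2}, fix a configuration $\xi$ on $[j,k]$, and let $\zeta$ be its restriction to $[j+1,k-1]$. For a configuration $\eta$ on $B$, let
\[
\phi_j=\frac{\mu(\eta|\zeta,\xi_j)}{\mu(\eta|\zeta)},\qquad
\phi_k=\frac{\mu(\eta|\zeta,\xi_k)}{\mu(\eta|\zeta)},\qquad
\phi_{jk}=\frac{\mu(\eta|\zeta,\xi_j,\xi_k)}{\mu(\eta|\zeta)}.
\]
Then $F^+_{[j,k]}(\xi)=\sum_\eta\mu(\eta|\zeta)F^+(\eta)\,(\phi_{jk}-\phi_j-\phi_k+1)$. By Proposition~\ref{prop:sharp}, $|\log\phi_j|$ and $|\log\phi_k|$ are at most $\delta_m$. By Bayes' formula and Proposition~\ref{prop:strong}(ii),
\[
\frac{\phi_{jk}}{\phi_j\phi_k}=\frac{\mu(\xi_j,\xi_k|\zeta,\eta)}{\mu(\xi_j|\zeta,\eta)\mu(\xi_k|\zeta,\eta)}\cdot\frac{\mu(\xi_j|\zeta)\mu(\xi_k|\zeta)}{\mu(\xi_j,\xi_k|\zeta)}=1+O(e^{-\kappa(k-j)}).
\]
Therefore $\phi_{jk}-\phi_j-\phi_k+1=(\phi_j-1)(\phi_k-1)+O(e^{-\kappa(k-j)})$, uniformly in $\eta$.
\end{proof}

\subsection{The operator $\cL$ and its bounds}

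Let $\alpha=\varepsilon\kappa/4$. Let $\cB$ be the Banach space of sequences $f=(f_n)_{n\ge1}$, $f_n\in\cF_n$, with norm $\|f\|=\sum_ne^{\alpha n}\|f_n\|_\infty$. By \eqref{norm}, the map $\ev f:=\sum_n[f_n]$ is bounded from $\cB$ to $\widehat\cH$.

To a local $F$ supported in $\{z_0\ge0\}$ we associate $\pi(F)\in\cB$, by translating all its components to the origin:
\[
\pi(F)_n:=\sum_{j\in\Z}e^{iptj}\,\tau_{(0,-jt)}F_{[j,j+n-1]}.
\]
We have $[\tau_{(0,jt)}G]=e^{iptj}[G]$. Together with \eqref{sumJ} and the Markov property, this gives $\ev\pi(F)=[F]$. In particular $\ev\cB$ is dense in $\widehat\cH$. Define
\[
\cL f:=\sum_n\pi(f_n^+),\qquad\text{so that}\qquad\ev\circ\cL=P\circ\ev .
\]
We will use the elementary bound
\begin{equation}\label{elem}
\sum_{j\le k}e^{\alpha(k-j+1)}e^{-2\alpha(d_j+d_k)}\le C\alpha^{-2}e^{\alpha n}.
\end{equation}
With \eqref{key1}, it shows that $\cL$ is bounded. It also shows that $\|\pi(F^+)\|\le C_n\|F\|_1$ for $F\in\cF_n$. For a configuration $\xi$ on an interval $J\subset[0,n-1]$, let $u_\xi=\mathbf 1_{\{\sigma_J=\xi\}}/\mu(\xi)$. Since $\|u_\xi\|_1=1$, we obtain
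\begin{equation}\label{smooth}
|P[u_\xi]|\le C_n .
\end{equation}

\begin{proposition}\label{prop:DF}
For $m$ large enough, depending on $\varepsilon$, $\cL$ is the sum of a bounded operator of finite rank and an operator of norm at most $r/2$. Moreover,
\begin{equation}\label{DF}
\|\cL f\|\le\tfrac r2\|f\|+C\,|\ev f|\qquad\text{for all }f\in\cB.
\end{equation}
\end{proposition}

\begin{proof}
Let $n_*=\lceil2\lambda m/\kappa\rceil+2$. Write $\cL=\cL_\le+\cL_>$, where $\cL_\le$ keeps the components $(\cL f)_n$ with $n\le n_*$. This operator has finite rank.

If $k-j\ge n_*$, then $e^{-\kappa(k-j)}\le\delta_m^2$. Interpolating between \eqref{key1} and \eqref{key2}, we get
\[
\|F^+_{[j,k]}\|_\infty\le C\,\delta_m^{2(1-\varepsilon)}e^{-2\alpha(d_j+d_k)}\|F\|_\infty .
\]
By \eqref{elem}, $\|\cL_>\|\le C\alpha^{-2}\delta_m^{2(1-\varepsilon)}\le Cm^Ce^{-(2-2\varepsilon)\lambda m}$. This is at most $r/2$ for $m$ large, and we fix such an $m$.

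Now let $n\le n_*$. By translation invariance, $(\cL f)_n$, evaluated at a given configuration, is a signed sum of at most four terms
\[
\sum_{n'}\sum_je^{iptj}\Cov\big(u_\xi,\tau_{(0,-jt)}f_{n'}^+\big)=([u_\xi],P\ev f)=(P[u_\xi],\ev f).
\]
Here $\xi$ is the restriction of the configuration to a subinterval of $[0,n-1]$. By \eqref{smooth}, each term is at most $C|\ev f|$ in modulus. This proves \eqref{DF}.
\end{proof}

\subsection{Counting the eigenvalues}

\begin{proposition}\label{prop:count}
There are constants $N$ and $L$ such that the spectral subspace $\mathcal E\subset\widehat\cH$ of $P$ for $[r,1]$ has dimension at most $N$. For every normalized eigenvector $\psi\in\mathcal E$ there is $F\in\cF_L$ with $\|F\|_\infty\le C$ and $|(\psi,[F])|\ge\frac12$.
\end{proposition}

\begin{proof}
By Proposition~\ref{prop:DF}, the essential spectral radius of $\cL$ is at most $r/2$. Choose $r'\in(r/2,r)$ such that the circle of radius $r'$ avoids the spectrum. Then $\cB=\cB'\oplus\cB''$, where both summands are invariant, $\cB'$ is finite dimensional, the eigenvalues of $\cL$ on $\cB'$ have modulus larger than $r'$, and $\|\cL^k|_{\cB''}\|=O(r'^k)$.

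It follows that $\ev\cB''$ is orthogonal to $\mathcal E$. The space $\ev\cB'$ is finite dimensional and $P$-invariant, so it is spanned by eigenvectors of $P$. Since $\ev\cB$ is dense, we conclude that $\mathcal E\subset\ev\cB'$. The kernel of $\ev$ is $\cL$-invariant, and by \eqref{DF} the norm of $\cL$ on it is at most $r/2$. Hence $\ev$ is injective on $\cB'$.

Let $P\psi=\varrho\psi$, with $|\psi|=1$ and $\varrho\ge r$. We have just shown that $\psi=\ev f$ for some $f$ with $\cL f=\varrho f$. Then \eqref{DF} gives $\|f\|\le2C/r$. We have $1=\sum_n(\psi,[f_n])$, and by \eqref{norm} the terms with $n>L$ contribute at most $\frac12$, if $L$ is a large constant. The function $F=\sum_{n\le L}f_n$ has the required properties.

Finally, write $F=\sum_\xi\mu(\xi)F(\xi)u_\xi$, where $\xi$ runs over the configurations on $[0,L-1]$. By Cauchy--Schwarz,
\[
c\le\sum_\xi\mu(\xi)\,|(\psi,[u_\xi])|^2\le r^{-2}\sum_\xi\mu(\xi)\,|(\psi,P[u_\xi])|^2 .
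\]
Sum this inequality over an orthonormal basis of $\mathcal E$ consisting of eigenvectors. Bessel's inequality and \eqref{smooth} give $c\dim\mathcal E\le r^{-2}\max_\xi|P[u_\xi]|^2\le C$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lattice}]
The bound on the dimension, and its uniformity, follow from Proposition~\ref{prop:count} after renaming $3\varepsilon$ as $\varepsilon$. The expansion \eqref{expansion} is the spectral theorem, applied after a fixed time translation of $\theta F$ and $G$. Finally, $\sum_x\Cov(\sigma_0,\sigma_{(n,x)})\ge\Cov(\sigma_0,\sigma_{(n,0)})$ by FKG. Hence $M$ belongs to the spectrum of $H_0$, which is discrete near $M$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:conf}]
We use two facts from the exact solution at $h=0$ \cite{SML64,MW73}. First, $M(\beta,0)=2\gamma(0)$. Second, the sum over a row of the horizontal bond variables is quadratic in the fermions, and it creates the pair $(k,-k)$ with non-zero amplitude for all $0<k<\pi$. Thus the spectral measure of $F=\sigma_{(0,0)}\sigma_{(0,1)}$ for $H_0$ has a positive density on $(2\gamma(0),2\gamma(\pi))$.

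By the GHS inequality, the spin covariances decrease with $h\ge0$, so $M(\beta,h)\ge2\gamma(0)$. The first claim now follows from Theorem~\ref{thm:lattice}. As $h\downarrow0$, $\mu_{\beta,h}$ converges to $\mu_{\beta,0}$, and \eqref{gap} holds with a uniform rate. Therefore the moments $\langle F,T^nF\rangle_0$ converge, and the spectral measure of $F$ converges weakly. An open interval charged by the limit measure is charged for all small $h$, so it contains a point of the spectrum. Below $4\gamma(0)$, such a point is an isolated eigenvalue.
\end{proof}

\section{Correlation functions in the scaling limit}\label{sec:limit}

In this section $\beta=\beta_c$, $h=a^{15/8}$, and $a$ is small. Constants do not depend on $a$. We use the bound of \cite{CJN20a}: for $h'\in(0,1]$ and $z\ne0$, under $\mu_{\beta_c,h'}$,
\begin{equation}\label{CJN}
0\le\Cov(\sigma_0,\sigma_z)\le C|z|^{-1/4}e^{-c\,h'^{8/15}|z|},\qquad\text{and hence}\qquad M(\beta_c,h')\ge c\,h'^{8/15}.
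\end{equation}
We also need exponential moments. Let $X$ be the centred variable obtained by testing $\Phi_a$ against a bounded function of bounded support. By \cite{DSS23} and the critical bound $\langle\sigma_0\sigma_z\rangle_0\le C|z|^{-1/4}$, the variance of $X$ is bounded, uniformly in $a$ and in any additional external field. Hence
\begin{equation}\label{expmom}
\E e^{uX}\le e^{Cu^2}\qquad\text{for all }u\in\mathbb R.
\end{equation}

Define $\rho_a$ by
\[
a^{3/4}\sum_x\Cov(\sigma_0,\sigma_{(n,x)})=\int e^{-m'an}\,d\rho_a(m'),\qquad n\ge1.
\]
This is the rescaled spectral measure of $\sigma_0$ for $H_0$. It is supported in $[M/a,\infty)$, and by \eqref{CJN} its total mass is bounded.

By \eqref{expmom}, the covariances of $\Phi_a$ converge to those of $\Phi$, and \eqref{CJN} allows us to sum them over horizontal translations. So the Laplace transform of $\rho_a$ converges to $s\mapsto\int\mathcal G(s,y)\,dy=\int e^{-m's}d\rho(m')$, as a distribution on $(0,\infty)$. By monotonicity it also converges pointwise. Therefore $\rho_a\to\rho$ vaguely on $[0,\infty)$. Since $\rho\neq0$, the ratio $M/a$ stays bounded. With \eqref{CJN}, this gives $M\asymp a$ and $t\asymp1/a$.

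It remains to exclude that the atom of $\rho_a$ at $M/a$ disappears in the limit.

\subsection{The residue of the lowest level}

\begin{proposition}\label{prop:res}
There is $c>0$ such that $\rho_a(\{M/a\})\ge c$ for all small $a$.
\end{proposition}

\begin{proof}
For real local $F,G$, define
\[
b(F,G):=\lim_{n\to\infty}\frac{e^{Mn}}t\sum_x\Cov(\theta F,\tau_{(n,x)}G).
\]
If $F,G$ are supported in $\{z_0\ge0\}$, this is $t^{-1}\langle F,\Pi G\rangle_0$, where $\Pi$ is the projection on the eigenspace of $H_0$ with eigenvalue $M$. The general case reduces to this one, because $b(\tau_{(k,y)}F,G)=e^{-Mk}b(F,G)$. Thus $b$ is symmetric and positive semi-definite, and we write $|F|_b=b(F,F)^{1/2}$. By FKG, $b(F,G)\ge0$ if $F$ and $G$ are increasing.

Let $L$ be given by Proposition~\ref{prop:count}, with $\varepsilon=\frac14$. Let $A$ be the union of the blocks $0,\dots,L-1$ of $R_0$, and let $D=[-t,t]\times[-t,(L+1)t]$. We first note that
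\begin{equation}\label{bL1}
|F|_b\le C\|F\|_1\qquad\text{if $F$ is supported in $D$.}
\end{equation}
Indeed, we may replace $F$ by its conditional expectation given the spins at distance at least $t$ from $D$, without changing $b$. By Lemma~\ref{lem:compare}(i), the new function is bounded by $C\|F\|_1$. The expression defining $b(F,F)$ is non-increasing in $n\ge5t$, by the spectral theorem. At $n=5t$ it is at most $C\|F\|_1^2$, by \eqref{gap} in the horizontal direction.

\medskip
\noindent\emph{Step 1: fixing the spins of $A$ excites the lowest level.}
Let $u_\pm=\mathbf 1_{\{\sigma_A=\pm\}}/\mu(\sigma_A=\pm)$ and $Y=u_+-u_-$. This is an increasing function. We claim that $|Y|_b\ge c$.

Apply Proposition~\ref{prop:count} to $\iota\psi$, where $\psi$ is a normalized eigenvector of $H_0$ with eigenvalue $M$. Using \eqref{iota}, and taking a real or imaginary part, we find a real $F\in\cF_L$ with $\|F\|_\infty\le C$ and $|F|_b\ge\frac14$.

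Let $\tau=\tau_{(n,x)}$, and consider the four numbers $\Cov(u_\pm,\tau u_{\pm})$, with independent choices of the two signs. By FKG, $\Cov(Y,\tau Y)$ is the sum of their moduli. For $n$ large they are small, uniformly in $x$. Lemma~\ref{lem:extreme} then gives $I(A,\tau A)\le2\Cov(Y,\tau Y)$. Hence $|\Cov(F,\tau F)|\le C\Cov(Y,\tau Y)$. Summing over $x$ and letting $n\to\infty$ proves the claim.

\medskip
\noindent\emph{Step 2: a strong field hides the spins of $A$.}
Let $s=\lfloor\nu t\rfloor$ with $\nu$ small, and let $Q=[-s,s]\times[-t,(L+1)t]\subset D$. Let $X$ be the sum of $a^{15/8}(\sigma_z-\E\sigma_z)$ over the interior of $Q$. For $\fh$ large, set
\[
w_\pm=\frac{e^{\pm\fh X}}{\E e^{\pm\fh X}},\qquad\bar u_\pm=\frac{u_\pm w_\pm}{\E[u_\pm w_\pm]}.
\]
By FKG, the measure $\bar u_+\mu$ dominates $u_+\mu$, and $\bar u_-\mu$ is dominated by $u_-\mu$. Therefore
\begin{equation}\label{step2a}
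|Y|_b^2\le b(\bar u_+-\bar u_-,Y).
\end{equation}

Inside $Q$, the measure $w_\pm\mu$ has the same conditional laws as the Ising measure in the uniform field $(1\pm\fh)a^{15/8}$. By \eqref{CJN} and spin flip symmetry, the gap of that measure is at least $c\,\fh^{8/15}a$. Let $I_\pm$ be the value of $I(A,\partial Q)$ for that measure. By \eqref{chain}, $I_\pm$ is at most the dependence between $A$ and the bottom side, plus the dependence between $A$ and the other three sides given the bottom. Lemma~\ref{lem:rect} and its reflection give
\[
I_\pm\le C\exp\big(C/\nu-c\,\nu\,\fh^{8/15}\big)+Ce^{-c/\nu},
\]
provided the right side is small. Given $\epsilon'>0$, we choose first $\nu$ and then $\fh$ so that $I_\pm\le\epsilon'$.

Under $w_\pm\mu$, the conditional probability of $\{\sigma_A=\pm\}$ given $\sigma_{\partial Q}$ is then within a factor $e^{2\epsilon'}$ of its mean. The ratio of these two quantities equals $\E[\bar u_\pm|\sigma_{\partial Q}]/\E[w_\pm|\sigma_{\partial Q}]$. Hence $\|\E[\bar u_\pm-w_\pm|\sigma_{\partial Q}]\|_1\le C\epsilon'$. Conditioning on $\sigma_{\partial Q}$ does not change $b$, so \eqref{bL1} gives
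\begin{equation}\label{step2b}
|\bar u_\pm-w_\pm|_b\le C\epsilon'.
\end{equation}
The constant here does not depend on $\nu$ or $\fh$.

\medskip
\noindent\emph{Step 3: comparison with the magnetization.}
Let $g_\pm(X)=\min\{e^{\pm\fh X},\Gamma\}/\E e^{\pm\fh X}$. The denominators are at least $1$, by Jensen's inequality. By \eqref{expmom} and \eqref{bL1}, we can choose $\Gamma$ independently of $a$ so that $|w_\pm-g_\pm(X)|_b\le\epsilon'$.

The function $g_+-g_-$ has Lipschitz constant at most $2\fh\Gamma$. So $2\fh\Gamma X-g_+(X)+g_-(X)$ is increasing in the spins, and
\[
b\big(g_+(X)-g_-(X),Y\big)\le2\fh\Gamma\,b(X,Y).
\]
Combining this with \eqref{step2a}, \eqref{step2b} and Cauchy--Schwarz, we get $|Y|_b\le2\fh\Gamma\,|X|_b+C\epsilon'$. By Step 1, a small fixed $\epsilon'$ gives $|X|_b\ge c$.

Finally, $Q$ contains $O(t^2)$ sites, and $e^{-Mz_0}\le C$ on $Q$. Since $t\asymp1/a$,
\[
c\le|X|_b^2\le Ca^{15/4}t^4\,b(\sigma_0,\sigma_0)=Ca^{15/4}t^3a^{-3/4}\rho_a(\{M/a\})\le C\rho_a(\{M/a\}).\qedhere
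\]
\end{proof}

\subsection{Conclusion of the proof}

\begin{proof}[Proof of Theorem~\ref{thm:limit}]
Let $m_*$ be a limit point of $M/a$ as $a\to0$. Since $\rho_a$ is supported in $[M/a,\infty)$, we have $\rho([0,m_*))=0$. By Proposition~\ref{prop:res}, $\rho(\{m_*\})\ge c$. Hence $m_*=m_1$. This shows that $M/a\to m_1$, and that $m_1$ is an atom of $\rho$.

By Theorem~\ref{thm:lattice}, the restriction of $\rho_a$ to $[0,(2-\varepsilon)M/a]$ consists of at most $N(\varepsilon)$ atoms. This property passes to the vague limit on $[0,(2-\varepsilon)m_1)$. The expansion of $\mathcal G$ now follows from \eqref{KL}, with $Z_k=m_k\,\rho(\{m_k\})/\pi$.
\end{proof}

\begin{remark}
The discreteness is not special to the two-point function. Let $F$ be a bounded continuous function of finitely many smeared fields supported at positive times. By convergence in law and \eqref{gap}, its zero-momentum spectral measure is the vague limit of the lattice ones. Along a subsequence the rescaled eigenvalues of $H_0$ converge, and they do not depend on $F$. Hence, below $(2-\varepsilon)m_1$, all these measures are supported on one set of at most $N(\varepsilon)$ points, whose minimum is $m_1$.
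\end{remark}

\appendix
\section{Proof of Proposition~\ref{prop:S} below the critical temperature}\label{app}

Let $\beta>\beta_c$ and $h>0$. Here all constants may depend on $\beta$ and $h$. Conditional probabilities of single spins are bounded below, so (S3) holds for every $t$, with $C_0$ depending on $t$.

By \cite{SS95}, the magnetizations at the centre of a box of radius $n$, with plus and with minus boundary conditions, differ by at most $Ce^{-cn}$. By monotone coupling, we obtain the following.
\begin{itemize}
\item[(W)] Consider two conditioned versions of the model, neither of which has a conditioned spin within distance $n$ of a finite set $D$. Their marginals on $D$ differ by at most $C|D|e^{-cn}$ in total variation.
\end{itemize}

\emph{Condition (S1).} Consider a strip of height at most $2t$, with pinned boundary rows and possibly some pinned spins on one interior row. Given a block $z$, let $V_j$ be the union of the two vertical segments crossing the strip at horizontal distance $jt$ from $z$. Condition on two different configurations on $V_j$, with the same pins elsewhere, and compare the resulting laws on $V_{j+1}$.

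If $C'$ is large, (W) allows us to couple the sites of $V_{j+1}$ at distance at least $C'\log t$ from the three rows, with probability at least $\frac12$. There remain $O(\log t)$ unpinned sites. Under any conditioning, they are all $+$ with probability at least $t^{-C}$. So the two laws on $V_{j+1}$ can be coupled with probability at least $1/\ell$, where $\ell=t^{C_1}$. The same is true for $V_{j-1}$ in place of $V_{j+1}$.

By the Markov property, each step, outwards or inwards, therefore multiplies the total variation distance by at most $1-1/\ell$, as long as the pins agree on the side towards which we move. The outward steps give (S1).

\emph{Condition (S2).} As in the proof of Proposition~\ref{prop:S}, it suffices to bound the oscillation of $\log r(\eta)$. Change the block one site $x$ at a time. Each change contributes at most a constant times the largest effect of $\eta$, in total variation, on the spin at $x+(1,0)$, in the strip between $R_0$ and $R_t$.

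By (W), for two choices of $\eta$ we can couple the spins of $R_{\lfloor t/2\rfloor}$ within horizontal distance $2t^2\ell$ of $x$, except with probability $Ct^2\ell e^{-ct}$. When they agree, we can make $t\ell$ inward steps in the strip between $R_0$ and $R_{\lfloor t/2\rfloor}$. These reduce the remaining effect to $e^{-t}$. Hence $\delta_0\le Ct^3\ell e^{-ct}$, and $\ell^2\delta_0\le c_*$ for $t$ large. \qed

\end{document}
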